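\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\md}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\WF}{\mathrm{WF}_a}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
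\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Uniform analyticity of quasinormal modes]{Uniform analyticity and counting of quasinormal modes in the Kerr and Kerr-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth mode solutions of stationary analytic wave equations in subextremal Kerr and Kerr-de Sitter spacetimes are real analytic, at every complex frequency $\s$, without axisymmetry of the equation and without conditions at infinity.
Their derivatives of order $k$ obey the optimal bound $C^{k+1}(k+\abs\s)^k$.
In the Kerr-de Sitter spacetime, we determine exactly the Killing vector fields for which the underlying estimate holds, and we prove that a disc of radius $R$ contains $O(R^3)$ quasinormal frequencies.
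The estimate is valid in every analytic stationary spacetime in which the null geodesics orthogonal to the Killing vector field are red-shifted.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A quasinormal mode of a stationary black hole is a solution of a linear wave equation which is smooth across the future horizons and depends on time through a factor $e^{-i\s t}$, with $\s\in\C$.
Such solutions describe how the black hole rings down.
In the Kerr-de Sitter spacetime, the frequencies $\s$ form a discrete set and general waves can be expanded in the modes, by work of Dyatlov \cite{D11}, Vasy \cite{V13} and Petersen and Vasy \cite{PV25}.
For the Kerr spacetime, see Gajic and Warnick \cite{GW24} and Stucker \cite{St24}.

The equation for the modes is not elliptic, so their analyticity is a genuine question.
After results of Lebeau and Zworski \cite{LZ19} and Zuily \cite{Z17}, it was settled for non-rotating black holes by Galkowski and Zworski \cite{GZ21}.
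Petersen and Vasy \cite{PV23, PV24} treated rotating black holes.
They split a mode into angular Fourier components, apply \cite{GZ21} to each component, and use Fredholm theory to see that only finitely many components occur.
This requires an axisymmetric equation and, in the Kerr spacetime, restrictions on $\s$ and on the behavior at infinity.
It also gives no bounds.
They suggest in \cite{PV23} that analyticity might hold in the general setting of \cite{V13}, where the flow inside the radial set is non-trivial.
An analytic radial estimate with such internal dynamics was proven for geodesic vector fields by Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite[Prop.~4.13]{GGJ22}.

On the quantitative side, J\'ez\'equel \cite{J22} used analytic microlocal methods to show that a Schwarzschild-de Sitter spacetime has $O(R^3)$ quasinormal frequencies of modulus at most $R$.
Hitrik and Zworski \cite{HZ24} proved that this is sharp; see also \cite{St26} for the Schwarzschild spacetime.
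The Kerr-de Sitter case is left open in \cite{J22}, even for slow rotation, because bicharacteristics then pass through the domain of outer communication.

In this paper we prove analyticity without the restrictions above, with optimal dependence on $\s$, and we obtain the bound $O(R^3)$ in the full subextremal range.
The idea is the following.
The high spatial frequencies of a mode travel along null geodesics orthogonal to the Killing vector field.
If these geodesics are red-shifted by a large factor $L$, then waiting for a fixed time multiplies the derivatives of order $N$ by about $L^{-N}$, whereas the mode itself changes only by a factor $e^{O(\abs{\Im\s})}$.
For large $N$, the two facts are compatible only if the derivatives of order $N$ are as small as the error terms, and these are of analytic size.
That the red-shift improves with each derivative is well known from Dafermos and Rodnianski \cite{DR13}, Vasy \cite{V13} and Warnick \cite{W15}.
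What is new here is the control of the errors as $N\to\infty$.
We obtain it from energy estimates and the classical propagation of analytic singularities, and use neither \cite{GZ21} nor Fredholm theory.

The results are stated in the remainder of this introduction.
Section~\ref{sec: tools} collects the microlocal tools, and Section~\ref{sec: general} contains the main estimate.
We count frequencies in Section~\ref{sec: counting}, localize at Killing horizons in Section~\ref{sec: horizons}, and check the geometric hypotheses for rotating black holes in Section~\ref{sec: Kerr}.
The appendix shows that a red-shift is necessary.

\subsection{Kerr and Kerr-de Sitter spacetime}

For $m>0$, $\Lambda\geq0$ and $a\in\R$, put
\[
\mu(r)=(r^2+a^2)\Big(1-\frac{\Lambda r^2}3\Big)-2mr,\quad b=1+\frac{\Lambda a^2}3,\quad c(\theta)=1+\frac{\Lambda a^2}3\cos^2\theta .
\]
We assume subextremality, i.e.\ that all roots of $\mu$ are real and simple.
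If $\Lambda>0$, the two largest roots are denoted by $r_e<r_c$.
If $\Lambda=0$, the largest root is denoted by $r_e$, and $r_c=\infty$.
As in \cite[Sec.~1.1]{PV23}, the spacetime extended over the future horizons is
\[
M_*=\R_{t_*}\times(r_e-\delta,r_c+\delta)_r\times S^2_{\phi_*,\theta},
\]
with $\delta>0$ small.
Its dual metric $G$ is given by
\begin{equation}\label{eq: dual metric}
(r^2+a^2\cos^2\theta)\,G(\xi,\xi)=\mu\xi_r^2-2f\cW\xi_r-\frac{1-f^2}{\mu}\cW^2+\cC,
\end{equation}
where
\[
\cW=b\big((r^2+a^2)\xi_t+a\xi_\phi\big),\qquad
\cC=c(\theta)\xi_\theta^2+\frac{b^2(a\sin^2\theta\,\xi_t+\xi_\phi)^2}{c(\theta)\sin^2\theta}.
\]
Here $f=f(r)$ is real analytic, with $f(r_e)=-1$ and, if $\Lambda>0$, $f(r_c)=1$.
It is chosen so that $\md t_*$ is timelike, cf.\ \cite[Rmk.~1.1]{PV25}.

We define modes with respect to a Killing vector field
\[
T=\pa_{t_*}+\Omega\,\pa_{\phi_*},\qquad\Omega\in\R .
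\]
If $\Lambda>0$, we call $T$ \emph{admissible} if it is timelike everywhere on $\{r=r_0\}$, for some $r_0\in(r_e,r_c)$.
If $\Lambda=0$, we call $T$ admissible if $\Omega=0$.
Let $t=t_*$, and let $y\in\R^3$ be the point with spherical coordinates $(r,\theta,\phi_*-\Omega t_*)$.
Then $M_*=\R_t\times Y$ for an open shell $Y\subset\R^3$, and $T=\pa_t$.
Tensors are identified with their components in the coordinates $(t,y)$.
We consider wave operators
\[
P=\nabla^*\nabla+A\circ\nabla+B
\]
on complex tensor fields of a fixed type, with tensor fields $A$ and $B$ as coefficients.
The first main result reads as follows.

\begin{thm}\label{thm: Kerr}
Let $M_*$ be a subextremal Kerr or Kerr-de Sitter spacetime, and assume that
\begin{itemize}
\item $T$ is admissible,
\item $A$ and $B$ are real analytic, with $\Lie_TA=0$ and $\Lie_TB=0$.
\end{itemize}
Let $\s\in\C$, and let $u=e^{-i\s t}v(y)$ be a smooth tensor field on $M_*$.
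\begin{enumerate}[label=(\roman*)]
\item If $Pu$ is real analytic, then so is $u$.
\item For each compact $K_1\subset Y$, there are a compact $K_2\subset Y$ and a constant $C$, independent of $\s$ and $u$, such that $Pu=0$ implies
\begin{equation}\label{eq: Bernstein}
\norm{\pa^\alpha v}_{L^2(K_1)}\leq C^{\abs\alpha+1}\big(\abs\alpha+\abs\s\big)^{\abs\alpha}\norm v_{L^2(K_2)}\qquad\text{for all }\alpha .
\end{equation}
\end{enumerate}
\end{thm}

By \eqref{eq: Bernstein} and Taylor's formula, all modes extend holomorphically to one and the same complex neighborhood of $K_1$, where they are bounded by $Ce^{C\abs\s}\norm v_{L^2(K_2)}$.

Part (i) contains \cite[Thms.~1.1 and 1.2]{PV23} and the analyticity statement of \cite[Thm.~1.12]{PV24}.
Those results assume that the coefficients are also invariant under $\pa_{\phi_*}$.
Unless $u$ is an eigenvector of $\Lie_{\pa_{\phi_*}}$, they assume in addition that $Pu=0$ and, if $\Lambda=0$, that $\Im\s\geq0$ and that $u$, $A$ and $B$ satisfy conditions at infinity.
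For $\Lambda>0$, the paper \cite{PV24} allows $\Omega=a/(r_0^2+a^2)$ with $r_0\in[r_e,r_c]$.
These values form a compact subset of the open set of admissible $\Omega$, see Section~\ref{sec: Kerr}.

\begin{remark}
Both scales in \eqref{eq: Bernstein} are needed.
Since $\md t$ is not characteristic, the equation gives $\abs\s^2\norm v_{L^2}\leq C\norm v_{H^2}$ on any fixed relatively compact open set, for large $\abs\s$.
Moreover, every positive analytic function $v(y)$ is a mode of $\Box-(\Box v)/v$, so no regularity beyond analyticity can hold.
Subextremality is needed as well, see Remark~\ref{rmk: extremal}.
\end{remark}

Let $\mathcal N(R)$ be the dimension of the space spanned by all smooth solutions of $Pu=0$ which satisfy $(\Lie_T+i\s)^ku=0$ for some $k\in\N$ and some $\abs\s\leq R$.
Thus $\mathcal N(R)$ counts quasinormal frequencies with algebraic multiplicity.

\begin{thm}\label{thm: Kerr counting}
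Under the assumptions of Theorem~\ref{thm: Kerr}, if $\Lambda>0$, then
\[
\mathcal N(R)\leq C(1+R)^3\qquad\text{for all }R\geq0 .
\]
\end{thm}

For $a=0$, $\Omega=0$ and $P=\Box$, this is the bound of \cite{J22}, and \cite{HZ24} shows that the exponent cannot be lowered.

\subsection{Stationary spacetimes}

Neither theorem depends on the special structure of the Kerr family.

\begin{assumption}\label{ass: general}\
\begin{itemize}
\item $M=\R_t\times Y$, where $Y$ is a real analytic manifold of dimension $n\geq1$.
\item $g$ is a real analytic Lorentzian metric on $M$, with dual metric $G$, such that $T=\pa_t$ is Killing and $\md t$ is timelike.
\item $P$ is a second order differential operator on the pullback of a real analytic complex vector bundle over $Y$. Its coefficients are real analytic and independent of $t$, and its principal symbol is $G(\xi,\xi)\,\mathrm{Id}$.
\end{itemize}
\end{assumption}

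We write $P_\s=e^{i\s t}Pe^{-i\s t}$ for the induced operator on $Y$, and $\xi=\tau\,\md t+\eta$, with $\eta\in T^*Y$, for covectors.
An \emph{orthogonal null geodesic} is a maximal null bicharacteristic of $G$ with $\tau=0$.
It can be parametrized by $t$.
Its \emph{momentum} is $\abs\eta$, measured with an auxiliary Riemannian metric on $Y$.

\begin{definition}
The \emph{red-shift condition} holds if there is a compact set $K\subset Y$ such that every orthogonal null geodesic has unbounded momentum on the part of it which lies over $K$.
\end{definition}

For example, the condition holds if every orthogonal null geodesic is past incomplete and lies over $K$ in the far past.
It does not require a second Killing vector field, or one which is lightlike on a horizon.

Fix a locally finite cover of $Y$ by relatively compact open sets $Y_i$, with analytic coordinates and trivializations defined near $\overline{Y_i}$.
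For $U\Subset Y$, $N\in\N_0$ and $\la\geq1$, set
\begin{equation}\label{eq: norms}
\norm v_{N,\la,U}^2=\sum_i\sum_{\abs\alpha\leq N}\la^{2(N-\abs\alpha)}\norm{\pa^\alpha v}^2_{L^2(U\cap Y_i)} .
\end{equation}

\begin{thm}\label{thm: general}
Let Assumption~\ref{ass: general} and the red-shift condition hold.
For each open $U\Subset Y$, there are an open $U'\Subset Y$ and a constant $C$ such that
\begin{equation}\label{eq: main}
\norm v_{N,\la,U}\leq C^N\Big(\norm{P_\s v}_{N-1,\la,U'}+\la^N\norm v_{L^2(U')}\Big),\qquad\la=N+\abs\s,
\end{equation}
for all smooth $v$, all $\s\in\C$ and all integers $N\geq C(1+\abs{\Im\s})$.
Consequently, a smooth $v$ is real analytic whenever $P_\s v$ is, and the smooth solutions of $P_\s v=0$ satisfy \eqref{eq: Bernstein} on compact subsets $K_1$ of each chart.
\end{thm}

To count frequencies, we need that nothing enters from infinity.

\begin{thm}\label{thm: counting}
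In addition to Assumption~\ref{ass: general}, assume that
\begin{itemize}
\item there are a smooth proper function $\varrho:Y\to[0,\infty)$ and a number $\varrho_0>0$ such that, on $\{\varrho\geq\varrho_0\}$, the covector $\md\varrho$ is timelike and lies in the same time cone as $\md t$,
\item the momentum of every orthogonal null geodesic is unbounded as $t\to-\infty$.
\end{itemize}
Then $\mathcal N(R)\leq C(1+R)^n$ for all $R\geq0$.
\end{thm}

The next theorem is a converse to Theorem~\ref{thm: general}.

\begin{thm}\label{thm: converse}
Let $P=\Box$, acting on functions.
\begin{enumerate}[label=(\roman*)]
\item Under Assumption~\ref{ass: general}, suppose that \eqref{eq: main} holds for one $N\geq1$ and all $\s\in\R$.
Then every orthogonal null geodesic which passes over $U$ has unbounded momentum over $\overline{U'}$.
\item In a subextremal Kerr-de Sitter spacetime, the conclusion of Theorem~\ref{thm: general} holds if and only if $T$ is admissible.
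\end{enumerate}
\end{thm}

\subsection{Non-degenerate Killing horizons}

The local theorem of Petersen and Vasy \cite[Thm.~1.7]{PV23} also has a uniform version.
It is not a special case of Theorem~\ref{thm: general}, since no compactness is assumed along the horizon.

\begin{thm}\label{thm: local}
Assume that
\begin{itemize}
\item $\mathcal H$ is a real analytic lightlike hypersurface in a real analytic spacetime,
\item $W$ is a real analytic Killing vector field, lightlike and tangent along $\mathcal H$,
\item $\nabla_WW=\kappa W$ on $\mathcal H$, with $\kappa$ nowhere zero,
\item $P=\nabla^*\nabla+A\circ\nabla+B$, where $A$ and $B$ are real analytic and $W$-invariant.
\end{itemize}
Then each point of $\mathcal H$ is the origin of analytic coordinates $(t,y)$, with $W=\pa_t$, in which the following holds.
Every small neighborhood $U'$ of $y=0$ contains a neighborhood $U$ of $y=0$ such that \eqref{eq: main} holds for some $C$ and all $N\geq C(1+\abs{\Im\s})$.
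In particular, the two consequences stated in Theorem~\ref{thm: general} hold in $U$.
\end{thm}

\begin{remark}
Some questions are not settled here.
In general, the necessary condition in Theorem~\ref{thm: converse} is weaker than the red-shift condition, because the compact set may depend on the geodesic.
For inadmissible $T$, we disprove the estimate \eqref{eq: main}, but do not decide whether each individual smooth mode is analytic.
We prove no lower bound on $\mathcal N(R)$, and no counting result for $\Lambda=0$.
\end{remark}

\section{Uniform propagation of analytic singularities}\label{sec: tools}

Constants never depend on $N$, on $\s$ or on the section being estimated.
We write $\norm\cdot$ for the $L^2$ norm, and $\abs D$ and $1_\Gamma(D)$ for Fourier multipliers in the coordinates at hand.

A \emph{cutoff sequence} is a sequence $\chi_N\in C_c^\infty(\R^d;[0,1])$, supported in a fixed compact set, such that
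\[
\abs{\pa^{\alpha+\beta}\chi_N}\leq C_\alpha(C_\alpha N)^{\abs\beta}\qquad\text{for all }\alpha\text{ and all }\abs\beta\leq N .
\]
There are cutoff sequences which equal $1$ on a given compact set and are supported in a given neighborhood of it \cite[Thm.~1.4.2]{H90}.
Products of cutoff sequences are cutoff sequences, so they can be used to form finite partitions of unity.

We need two elementary facts about the norms \eqref{eq: norms} in a single chart.
If $k\leq N\leq\la$, and $\abs{\pa^\beta h}\leq C_1^N(C_1\la)^{\abs\beta}$ for $\abs\beta\leq N$, then the Leibniz rule gives
\begin{equation}\label{eq: Leibniz}
\norm{hu}_{k,\la}\leq C^N\norm u_{k,\la},
\end{equation}
where $C$ depends only on $C_1$ and the dimensions.
This applies to cutoff sequences and, on compact sets, to analytic functions.
For $u\in C_c^\infty(\R^d)$, the multinomial formula gives
\begin{equation}\label{eq: Fourier}
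d^{-N/2}\norm{\abs D^Nu}\leq\norm u_{N,\la}\leq2^{N/2}\big(\la^N\norm u+\norm{\abs D^Nu}\big).
\end{equation}

The analytic wave front set is denoted by $\WF$.
By \cite[Lem.~8.4.4]{H90}, if $\WF(w)$ is disjoint from $X\times\Gamma$, with $X$ compact and $\Gamma$ a closed cone, then every cutoff sequence supported in $X$ satisfies
\begin{equation}\label{eq: Hormander}
\abs{\widehat{\chi_Nw}(\zeta)}\leq C(CN/\abs\zeta)^N,\qquad\zeta\in\Gamma .
\end{equation}
The only deep result that we use is the following classical theorem.
See \cite[Ch.~III]{SKK73} and \cite{KK75, KS79, Sj82}, and see \cite{B77} for the equivalence of the various definitions of $\WF$.

\begin{thm}\label{thm: propagation}
Let $Q$ be a square system of differential operators with real analytic coefficients and principal symbol $q\,\mathrm{Id}$, where $q$ is real.
Let $w$ be a distribution.
Then $\WF(w)\subset\WF(Qw)\cup\{q=0\}$.
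A null bicharacteristic segment of $q$, which avoids $\WF(Qw)$ and on which the fiber derivative of $q$ does not vanish, is either contained in $\WF(w)$ or disjoint from it.
\end{thm}

The next lemma turns this qualitative statement into bounds which are uniform in the solution and in parameters.
Let $\cB$ be an open ball around $0$ in a Euclidean space of parameters $p$.

\begin{lemma}\label{le: uniform}
Let $Z\subset\R^d$ be open, $X\subset Z$ compact and $\Gamma\subset\R^d$ a closed cone.
Let $(w_j)_{j\in I}$ be a bounded family in $\mathcal D'(Z)$, indexed by any set, and let $p_j\in\frac12\cB$.
Assume that, for every $h\in\ell^1(I)$, the analytic wave front set of
\[
W_h=\sum_jh_j\,w_j\otimes\delta_{p_j}\in\mathcal D'(Z\times\cB)
\]
contains no point $(z,p;\zeta,0)$ with $z\in X$ and $\zeta\in\Gamma$.
Then, for each $k\in\N$ and each cutoff sequence supported in $X$, there is a $C$ such that
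\[
\abs{\widehat{\chi_Nw_j}(\zeta)}\leq(CN)^N\langle\zeta\rangle^{-N-k}\qquad\text{for all }j\in I,\ N\geq1,\ \zeta\in\Gamma .
\]
\end{lemma}

\begin{proof}
Let $\omega_N$ be a cutoff sequence in $\cB$ which equals $1$ near the closure of $\frac12\cB$.
Shifting the index of $\chi_N\otimes\omega_N$ by $k$ gives another cutoff sequence, since $k$ derivatives can be moved from $\beta$ to $\alpha$ in the definition.
Apply \eqref{eq: Hormander} to $W_h$, with this sequence and the cone $\Gamma\times\{0\}$.
We obtain a constant $C_h$ such that
\[
\Big\lvert\sum_jh_j\widehat{\chi_Nw_j}(\zeta)\Big\rvert\leq(C_hN)^N\langle\zeta\rangle^{-N-k},\qquad N\geq1,\ \zeta\in\Gamma .
\]
For $\abs\zeta\leq1$, this holds simply because $\chi_N$ is bounded in $C_c^\infty$.
The set of those $h$ for which the inequality holds with a given integer $C_h$ is closed, convex and symmetric, and these sets cover $\ell^1(I)$.
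By Baire's theorem, one of them contains a ball around $0$.
The claim follows by taking $h$ supported at a single index.
\end{proof}

\section{Real analyticity in stationary spacetimes}\label{sec: general}

The mechanism is visible in a first order model.

\begin{example}
Let $\kappa>0$.
Smooth solutions of $(\pa_t+\kappa y\pa_y)u=0$ satisfy $u(t,y)=u(0,e^{-\kappa t}y)$.
For a mode $u=e^{-i\s t}v$ and $t>0$, it follows that
\[
e^{t\Im\s}\sup_{\abs y\leq1}\abs{v^{(N)}}\leq e^{-N\kappa t}\sup_{\abs y\leq1}\abs{v^{(N)}} .
\]
Hence $v^{(N)}=0$ on $[-1,1]$ as soon as $N\kappa>-\Im\s$.
\end{example}

For wave equations, a similar contraction holds up to errors of analytic size.
On subsets of $M$, we use the norms \eqref{eq: norms} in the charts $\R\times Y_i$, now including $t$-derivatives, and we abbreviate $\norm u_{N,\cO}=\norm u_{N,N,\cO}$.

\begin{prop}\label{prop: red-shift}
Let $g^p$ and $P^p$ satisfy Assumption~\ref{ass: general} for $p$ near $0$, with coefficients which are jointly analytic in $(y,p)$.
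Let $U,U_1\Subset Y$ be open and let $K\subset U_1$ be compact.
Assume that every orthogonal null geodesic of $g^0$ which passes over $\overline U$ has unbounded momentum over $K$.
Then, for each $\e>0$, there are $J\in\N$, an open $U'\Subset Y$ and a constant $C$ such that
\begin{equation}\label{eq: red-shift}
\norm u_{N,(0,1)\times U}\leq\e^N\norm u_{N,(-J,J)\times U_1}+C^N\cR_N(u)
\end{equation}
for all smooth $u$, all $N\geq C$ and all $p$ in a neighborhood of $0$.
Here
\[
\cR_N(u)=\norm{P^pu}_{N-1,N,\cO}+\max_{0\leq j\leq N}N^{N-j}\norm{\pa_t^ju}_{L^2(\cO)},\qquad\cO=(-J,J)\times U' .
\]
If the momenta over $K$ are unbounded as $t\to-\infty$, then $(-J,J)\times U_1$ may be replaced by $(-J,0)\times U_1$ in \eqref{eq: red-shift}.
\end{prop}

\begin{proof}
\textbf{Step 1: Choices which do not depend on $\e$.}
Cover $K$ by finitely many open sets $U^\nu\Subset U_1\cap Y_{i(\nu)}$.
Choose cutoff sequences $\psi_N^\nu(y)$, supported in $U_1\cap Y_{i(\nu)}$ and equal to $1$ on $U^\nu$.
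By compactness and homogeneity, there are $\ell\in(0,1)$ and $c_0>0$ with the following property.
If a null bicharacteristic of $g^0$ lies over $K$ at a time $t'$, then, for $\abs{t-t'}\leq\ell$, it exists, stays over a single $U^\nu$, and satisfies $\abs{\xi(t)}\geq c_0\abs{\eta(t')}$ in the coordinates of $Y_{i(\nu)}$.

Let $\Theta_N(t)$ vanish for $t\leq-\ell/2$, equal $1$ for $t\geq\ell/2$, and obey the derivative bounds of a cutoff sequence.
The commutator $[P^p,\Theta_N]$ has order one.
By \eqref{eq: Leibniz} and \eqref{eq: Fourier}, the section
\[
F^0=\psi_N^\nu\,[P^p,\Theta_N(t-t')]u
\]
therefore satisfies
\begin{equation}\label{eq: F0}
\norm{\abs D^{N-1}F^0}\leq C_0^N\norm u_{N,(t'-1,t'+1)\times U_1} .
\end{equation}
Since $P^p$ does not depend on $t$, the constant $C_0$ is independent of $t'$.
It is also independent of $\nu$ and of small $p$.

\textbf{Step 2: Reduction to a microlocal estimate.}
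Let $L=8C_0/\e$.
Fix an index $i$, a point $x_0\in[0,1]\times\overline{U\cap Y_i}$ and a covector $\xi_0\neq0$, and work in the coordinates of $\R\times Y_i$.
We claim that there are a compact neighborhood $X$ of $x_0$ and a closed conic neighborhood $\Gamma$ of $\xi_0$ such that, for suitable $J$ and $U'$, small $p$, and every cutoff sequence $\chi_N$ supported in $X$,
\begin{equation}\label{eq: microlocal}
\norm{1_\Gamma(D)\abs D^N(\chi_Nu)}\leq C\Big(\frac{2C_0}L\Big)^N\norm u_{N,(-J,J)\times U_1}+C^N\cR_N(u).
\end{equation}
The constant $C$ may depend on all of these choices.

The claim implies the proposition.
Indeed, for fixed $x_0$, finitely many cones $\Gamma$ cover $\R^{n+1}$.
Take $\chi_N$ supported in the intersection of the corresponding sets $X$ and equal to $1$ near $x_0$, and use \eqref{eq: Fourier}.
Summing over finitely many $x_0$ and $i$ gives \eqref{eq: red-shift} with $C2^{N/2}(\e/4)^N$ in place of $\e^N$.
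This is smaller than $\e^N$ for large $N$.

If $\xi_0(T)\neq0$, choose $\Gamma$ so that $\abs\xi\leq C\abs\tau$ on it.
The left-hand side of \eqref{eq: microlocal} is then at most $C^N\norm{\pa_t^N(\chi_Nu)}\leq C^N\cR_N(u)$.
From now on we assume that $\xi_0(T)=0$.

\textbf{Step 3: A representation of $u$.}
Suppose first that $\xi_0$ is null for $g^0$, and consider the orthogonal null geodesic through $(x_0,\xi_0)$.
By Step 1, the part of it which lies over $K$ with $\abs t\leq3$ is compact.
By the hypothesis and Step 1, there are thus $\nu$ and $t'$, with $\abs{t'}\geq3$, such that the geodesic lies over $U^\nu$ and satisfies $\abs{\xi(t)}>L\abs{\xi_0}$ for $\abs{t-t'}\leq\ell$.
We assume that $t'\leq-3$; the other case follows by reversing $t$.
Under the hypothesis of the last sentence of the proposition, we can always take $t'\leq-3$, and that sentence will follow from \eqref{eq: F0}.
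Let $\gamma\subset M$ be the segment of the geodesic between the time $t'-\ell$ and $x_0$.

Modify $P^p$ smoothly, and independently of $t$, away from a neighborhood of the projection of $\gamma$ to $Y$.
We do this so that $\md t$ stays timelike and so that, outside a compact subset of $Y$, the operator is independent of $p$ and the metric is the sum of $-\md t^2$ and a complete Riemannian metric.
For small $p$, the modified spacetimes are globally hyperbolic, and the level sets of $t$ are Cauchy hypersurfaces.
Let $E^p$ be the retarded Green operator \cite[Ch.~3]{BGP07}.
By the energy estimate for the adjoint equation and duality,
\begin{equation}\label{eq: energy}
E^p:H^{-1}_{\mathrm{comp}}\to L^2_{\mathrm{loc}}\quad\text{is bounded, uniformly in }p .
\end{equation}

Choose cutoff sequences $\varphi_N^l(t)$, $l=1,\dots,l_0$, whose sum is $1$ near the time interval of $\gamma$.
If their supports are short enough, there are cutoff sequences $\tilde\psi_N^l(y)$, each supported in one chart, such that $\sum_l\varphi^l_N\tilde\psi_N^l=1$ on an open neighborhood $\cZ\Subset M$ of $\gamma$ which is independent of $N$.
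Shrinking $\cZ$, we may assume that $P^p$ is unmodified on $\cZ$, and that $\cZ\cap\{\abs{t-t'}\leq\ell\}$ lies over $U^\nu$.
Choose $J$ and $U'$ so large that $\cO$ contains $\overline\cZ$ and all supports involved.
With $F^0$ as in Step 1, define
\[
F^l=\varphi_N^l\tilde\psi_N^l\,\Theta_N(t-t')P^pu\quad(l\geq1),\qquad
w=\Theta_N(t-t')u-\sum_{l=0}^{l_0}E^pF^l .
\]
Then
\begin{equation}\label{eq: w}
P^pw=0\ \text{ in }\cZ,\qquad w=0\ \text{ for }t<t'-\ell/2 .
\end{equation}
By \eqref{eq: energy}, we also have
\begin{equation}\label{eq: low norms}
\norm w_{L^2(\cZ)}+\sum_l\norm{F^l}_{H^{-1}}\leq C\big(\norm u_{L^2(\cO)}+\norm{P^pu}_{L^2(\cO)}\big)\leq CN^{1-N}\cR_N(u).
\end{equation}

Now choose $X\subset\cZ\cap\{t>-1\}$, $\Gamma$ and a parameter ball $\cB$ so small that the following holds for $p\in\cB$.
Every null bicharacteristic of $g^p$ through a point $(x,\xi)\in X\times\Gamma$ can be followed back within $\cZ$ to the time $t'-\ell$, and it satisfies $\abs{\xi(t)}>L\abs\xi$ for $\abs{t-t'}\leq\ell$.
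By compactness, there is a $c_1>0$ such that all covectors on these segments, and all covectors $\xi$ over $X$, have length greater than $c_1\abs\xi$ in each chart containing them.
On $X$ we have $u=w+\sum_lE^pF^l$.

If $\xi_0$ is not null, we use the same construction with $\gamma=\{x_0\}$, $\Theta_N=1$ and $F^0=0$, and we choose $X\times\Gamma$ free of null covectors.
The second condition in \eqref{eq: w} is then dropped, and only the first assertion of Theorem~\ref{thm: propagation} is needed below.

\textbf{Step 4: The remainder.}
Consider the family of all pairs $(w,p)$ which satisfy \eqref{eq: w}, with $p\in\frac12\cB$ and $\norm w_{L^2(\cZ)}\leq1$.
Each $W_h$ formed from this family solves $P^pW_h=0$ on $\cZ\times\cB$, and it vanishes for $t<t'-\ell/2$.
Here we regard $P^p$ as a single operator on $\cZ\times\cB$.
Its bicharacteristics keep $p$ fixed and project to those of $g^p$.
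By Theorem~\ref{thm: propagation}, $\WF(W_h)$ contains no point with $(x,\xi)\in X\times\Gamma$ and $\xi\neq0$.
Lemma~\ref{le: uniform} with $k=n+1$, together with \eqref{eq: low norms}, yields
\[
\norm{1_\Gamma(D)\abs D^N(\chi_Nw)}\leq(CN)^N\norm w_{L^2(\cZ)}\leq C^N\cR_N(u).
\]

\textbf{Step 5: The source terms.}
Fix $l$, and put $L_0=L$ and $L_l=c_1$ for $l\geq1$.
Let $\chi'_N$ be a cutoff sequence which equals $1$ on the support of $F^l$ and is supported in a compact subset $X'$ of the same chart.
We arrange that $t>t'-\ell$ on $X'$ and, if $l=0$, that $\abs{t-t'}<\ell$ on $X'$.

Let $e^p(x,x')$ be the Schwartz kernel of $E^p$, with $x'$ in this chart.
For $x\in\cZ$, it satisfies $P^p_xe^p=\delta(x-x')\,\mathrm{Id}$, and it vanishes where $t(x)<t(x')$.
Form $W_h$ from the family $(e^p,p)$, $p\in\frac12\cB$, which is bounded by \eqref{eq: energy}.
Then $P_x^pW_h$ is supported in $\{x=x'\}$ and is annihilated by $\pa_x+\pa_{x'}$.
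Hence the covectors in its analytic wave front set have opposite $x$ and $x'$ components.

Suppose that $(x,x',p;\xi,-\xi',0)\in\WF(W_h)$, where $(x,\xi)\in X\times\Gamma$, $\xi\neq0$ and $x'\in X'$.
If $\xi$ is not null, Theorem~\ref{thm: propagation} gives $(x',\xi')=(x,\xi)$.
If $\xi$ is null, follow the bicharacteristic back to the time $t'-\ell$, near which $W_h$ vanishes.
The point $(x',\xi')$ stays fixed along the way.
By Theorem~\ref{thm: propagation}, the bicharacteristic must meet $\WF(P^p_xW_h)$, so $(x',\xi')$ lies on the segment issuing from $(x,\xi)$.
In both cases, Step 3 gives $\abs{\xi'}>L_l\abs\xi$.

Lemma~\ref{le: uniform} therefore applies to the closed cone $\{\xi\in\Gamma,\ \abs{\xi'}\leq L_l\abs\xi\}$, on which $\xi=0$ only at the origin.
Let $Q=\chi_NE^p\chi_N'$.
On this cone, the Fourier transform of the kernel of $Q$ at $(\xi,-\xi')$ is bounded by
\begin{equation}\label{eq: kernel}
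(CN)^N\langle\xi\rangle^{-N-n-3} .
\end{equation}

Write $F=F^l$, so that $\chi_NE^pF=QF$.
For $k\in\N_0$, let $F_k$ be the part of $F$ with frequencies $\abs{\xi'}\leq2^kL_l$.
If $\xi\in\Gamma$ and $2^k\leq\abs\xi<2^{k+1}$, then \eqref{eq: kernel} and the Cauchy-Schwarz inequality give
\[
\abs\xi^N\abs{\widehat{QF_k}(\xi)}\leq(CN)^N\langle\xi\rangle^{-(n+3)/2}\norm F_{H^{-1}} .
\]
The right-hand side is square integrable on $\R^{n+1}$.
For the complementary parts, we use only that $Q:H^{-1}\to L^2$ is bounded uniformly in $N$ and $p$:
\begin{align*}
\sum_{k\geq0}4^{(k+1)N}\norm{Q(F-F_k)}^2
&\leq C\int\sum_{k:\,2^kL_l<\abs{\xi'}}4^{(k+1)N}\,\frac{\abs{\hat F(\xi')}^2}{\abs{\xi'}^2}\,\md\xi'\\
&\leq C\Big(\frac2{L_l}\Big)^{2N}\norm{\abs D^{N-1}F}^2 .
\end{align*}
The frequencies $\abs\xi\leq1$ contribute at most $C\norm F_{H^{-1}}$.
Altogether,
\[
\norm{1_\Gamma(D)\abs D^N(\chi_NE^pF^l)}\leq C\Big(\frac2{L_l}\Big)^N\norm{\abs D^{N-1}F^l}+(CN)^N\norm{F^l}_{H^{-1}} .
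\]
The last term is at most $C^N\cR_N(u)$, by \eqref{eq: low norms}.
For $l\geq1$, so is the first term, by \eqref{eq: Leibniz} and \eqref{eq: Fourier}.
For $l=0$, the first term is controlled by \eqref{eq: F0}.
Together with Step 4, this proves \eqref{eq: microlocal}.
\end{proof}

\begin{cor}\label{cor: modes}
Under the hypotheses of Proposition~\ref{prop: red-shift}, for each $\e>0$ there are $U'\Subset Y$ and $C$ such that
\[
\norm v_{N,\la,U}\leq\e^N\norm v_{N,\la,U_1}+C^N\Big(\norm{P^p_\s v}_{N-1,\la,U'}+\la^N\norm v_{L^2(U')}\Big)
\]
for all smooth $v$, all $\s\in\C$, all $N\geq C(1+\abs{\Im\s})$ and all small $p$, where $\la=N+\abs\s$.
\end{cor}

\begin{proof}
Apply the proposition to $u=e^{-i\s t}v$, with $\e/(4e^2)$ in place of $\e$.
If $N\geq J\abs{\Im\s}$, then $e^{-N}\leq\abs{e^{-i\s t}}\leq e^N$ for $\abs t\leq J$.
Moreover,
\[
(\la/2)^{2k}\leq\sum_{j=0}^kN^{2(k-j)}\abs\s^{2j}\leq\la^{2k} .
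\]
It follows that
\[
\norm v_{N,\la,U}\leq(2e)^N\norm u_{N,(0,1)\times U},\qquad
\norm u_{N,(-J,J)\times U_1}\leq\sqrt{2J}\,e^N\norm v_{N,\la,U_1},
\]
and $\cR_N(u)$ is estimated in the same way.
Finally, $\sqrt{2J}\leq2^N$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: general}]
Enlarge $U$ so that it contains $K$, and apply Corollary~\ref{cor: modes} with $U_1=U$ and $\e=1/2$.
Since $v$ is smooth, $\norm v_{N,\la,U}$ is finite and can be absorbed.
This proves \eqref{eq: main}.

If $P_\s v$ is analytic, then, for fixed $v$ and $\s$, the right-hand side of \eqref{eq: main} is at most $(CN)^N$.
By the Sobolev embedding theorem, $v$ is analytic in $U$.

Now let $P_\s v=0$, let $K_1\subset U\cap Y_i$ be compact, and let $k=\abs\alpha\geq1$.
Let $N$ be the least integer with $N\geq k$ and $N\geq C(1+\abs{\Im\s})$, so that $\la\leq C(k+\abs\s)$.
Take a cutoff sequence in $U\cap Y_i$ which equals $1$ near $K_1$.
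By \eqref{eq: main}, \eqref{eq: Leibniz} and \eqref{eq: Fourier}, we have $\norm{\abs D^N(\chi_Nv)}\leq(C\la)^N\norm v_{L^2(U')}$.
H\"older's inequality on the Fourier side gives
\[
\norm{\pa^\alpha v}_{L^2(K_1)}\leq\norm{\chi_Nv}^{1-k/N}\norm{\abs D^N(\chi_Nv)}^{k/N}\leq C(C\la)^k\norm v_{L^2(U')},
\]
which is \eqref{eq: Bernstein}.
\end{proof}

\section{Counting quasinormal frequencies}\label{sec: counting}

As is customary in resonance counting, cf.\ \cite{J22} and the references there, we compare eigenvalues with singular values.
The operator to which we apply this is an averaged time translation.

\begin{proof}[Proof of Theorem~\ref{thm: counting}]
\textbf{Step 1: The norm.}
Let $K=\{\varrho\leq\varrho_0\}$, and fix an open set $U$ with $K\subset U\Subset Y$.
Along causal curves, $\md\varrho/\md t$ has a positive lower bound over each compact subset of $\{\varrho\geq\varrho_0\}$.
Hence every null geodesic lies over $K$ in the far past.
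The last assertion of Proposition~\ref{prop: red-shift} thus applies with $U_1=U$ and $\e=1/4$, and provides $J$ and $U'$.

Put $\cE(u)=\sum_{\abs\beta\leq1}\norm{\pa^\beta u(0,\cdot)}_{L^2(K)}$, where $\beta$ includes the $t$-derivative.
Let $\varrho_1>\max(\varrho_0,\sup_{U'}\varrho)$.
For small $c_2>0$, the lateral boundary of the region
\[
\{t\geq0,\ \varrho\leq\min(\varrho_0+c_2t,\varrho_1)\}
\]
is spacelike and faces the future.
The energy estimate in this region gives a $t_1\in\N$ such that, for each $t_2>t_1$,
\begin{equation}\label{eq: dependence}
\norm u_{L^2((t_1,t_2)\times U')}\leq C(t_2)\,\cE(u)\qquad\text{if }Pu=0 .
\end{equation}

Let $\cV$ be a finite dimensional space of smooth solutions which is invariant under $\pa_t$, and on which the eigenvalues $-i\s$ of $\pa_t$ satisfy $\abs\s\leq R$.
It suffices to bound $\dim\cV$.
With $S=t_1+J$, and with a large $N$ to be chosen, set
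\[
\norm u_*=\norm u_{N,(0,S+1)\times U} .
\]
This is a Hilbert norm on $\cV$.
Indeed, if $\norm u_*=0$, then $\cE(u)=0$.
Since \eqref{eq: dependence} has an analogue for every $U'$, and $u$ is an exponential polynomial in $t$, we get $u=0$.

\textbf{Step 2: The operator.}
Define operators on $\cV$ by
\[
\mathcal A=\Big(N\int_0^{1/N}e^{s\pa_t}\,\md s\Big)^N,\qquad\cK=e^{S\pa_t}\mathcal A .
\]
The operator $\mathcal A$ is an average of time translations by $s\in[0,1]$.
Applying $\pa_t$ to one of its $N$ factors turns that factor into $N(e^{\pa_t/N}-1)$.
By \eqref{eq: dependence}, therefore,
\[
\norm{\pa_t^j\mathcal Au}_{L^2((t_1,2S+J)\times U')}\leq C(2N)^j\cE(u),\qquad0\leq j\leq N .
\]
Let $a_k=\norm{\mathcal Au}_{N,(k,k+1)\times U}$.
For $t_1\leq k<S$, we have $a_k\leq\norm u_*$.
For $S\leq k\leq2S$ and large $N$, the time translates of \eqref{eq: red-shift} give
\[
a_k\leq3^{-N}\max_{k-J\leq j<k}a_j+(CN)^N\cE(u).
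\]
By induction, $a_k\leq3^{-N}\norm u_*+2(CN)^N\cE(u)$ for these $k$.
Since $\norm{\cK u}_*^2=\sum_{k=S}^{2S}a_k^2$, we conclude for large $N$ that
\begin{equation}\label{eq: contraction}
\norm{\cK u}_*\leq2^{-N-1}\norm u_*+(C_1N)^N\cE(u).
\end{equation}
The trace theorem gives $\cE(u)\leq CN^{2-N}\norm u_*$.
Hence $\norm\cK\leq C_2^N$ for some $C_2\geq1$.

\textbf{Step 3: Singular values.}
Cover $K$ by finitely many closed coordinate cubes, each contained in some $U\cap Y_i$, and let $N'=N-n-2$.
By the Sobolev embedding theorem, the $y$-derivatives of order $N'$ of the functions $\pa^\beta u(0,\cdot)$, $\abs\beta\leq1$, are bounded on these cubes by $C\norm u_*$.
Subdivide the cubes into cubes of side at most $\delta_1=(4enC_1)^{-1}$.
Let $\cV_0\subset\cV$ be the subspace on which all Taylor coefficients of order less than $N'$ of these functions vanish at the centers of the small cubes.
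Its codimension is at most $D=C_3N^n$, for some integer $C_3$.
For $u\in\cV_0$, Taylor's formula and the inequality $N^N/N'!\leq N^{n+2}e^N$ give
\[
(C_1N)^N\cE(u)\leq C(C_1N)^N\frac{(n\delta_1)^{N'}}{N'!}\norm u_*\leq CN^{n+2}4^{-N}\norm u_* .
\]
By \eqref{eq: contraction}, we have $\norm{\cK u}_*\leq2^{-N}\norm u_*$ on $\cV_0$, for large $N$.
Thus all but $D$ singular values of $\cK$ are at most $2^{-N}$.
If $\dim\cV\geq D$, it follows that
\begin{equation}\label{eq: determinant}
\abs{\det\cK}\leq(2C_2)^{ND}\,2^{-N\dim\cV} .
\end{equation}

\textbf{Step 4: Eigenvalues.}
The eigenvalues of $\cK$ are
\[
e^{-i\s S}\Big(\frac{e^z-1}z\Big)^N,\qquad z=-\frac{i\s}N,\quad\abs\s\leq R .
\]
For $\abs z\leq1/2$, we have $\abs{(e^z-1)/z}\geq1-\abs z\geq e^{-2\abs z}$.
Choose $N$ to be the least integer which is large enough for the previous steps and satisfies $N\geq4(S+2)R$.
Then each eigenvalue has modulus at least $e^{-(S+2)R}\geq2^{-N/2}$.
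Comparing with \eqref{eq: determinant}, we obtain
\[
\dim\cV\leq2D\log_2(2C_2)\leq C(1+R)^n .\qedhere
\]
\end{proof}

\section{Real analyticity near Killing horizons}\label{sec: horizons}

Near a piece of a horizon, the geodesics do not return to a smaller region, so the first term in Corollary~\ref{cor: modes} cannot be absorbed directly.
We instead use the corollary at all small scales, and absorb as in Simon's proof of the Schauder estimates \cite{Si97}.
This is the reason for allowing parameters in Section~\ref{sec: general}.

\begin{proof}[Proof of Theorem~\ref{thm: local}]
\textbf{Step 1: Rescaling.}
By \cite[Prop.~2.1]{PV23}, there are analytic coordinates $(t,r,z)$, with $z\in\R^{n-1}$, such that $W=\pa_t$, $\mathcal H=\{r=0\}$ and
\[
G|_{r=0}=2\pa_t\pa_r+h^{jk}(z)\pa_{z_j}\pa_{z_k},\qquad\pa_rG^{rr}|_{r=0}=2\kappa,
\]
where $h$ is positive definite.
We let $y=(r,z)$, and extend $P$ to all $t\in\R$ by invariance.
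Substitute
\[
r=d^2\tilde r,\qquad z=z_0+d\tilde z,\qquad p=(d,z_0),
\]
and let $P^p$ be the operator $d^2P$ in the variables $(t,\tilde r,\tilde z)$.
Since $G^{rr}$ and $G^{rz_j}$ vanish at $r=0$, the coefficients of $P^p$ are analytic in $p$ near $0$.
The principal symbol of $P^0$ is
\[
2\tau\xi+2\kappa\tilde r\xi^2+\abs\zeta_h^2,
\]
where $\kappa$ and $h$ are frozen at the origin, and $(\xi,\zeta)$ are dual to $(\tilde r,\tilde z)$.

On an orthogonal null geodesic of this symbol, $\xi\neq0$, the covector $\zeta$ is constant, $2\kappa\tilde r\xi^2=-\abs\zeta_h^2$ and $\dot\xi=-2\kappa\xi^2$.
Thus $\abs\xi$ increases to infinity in one direction, within the parameter length $(2\abs{\kappa\xi(0)})^{-1}$.
Meanwhile, $\tilde r$ tends monotonically to $0$, and $\tilde z$ moves by at most $C\abs{\tilde r(0)}^{1/2}$.
For a suitable constant $L\geq1$, the geodesic hypothesis of Proposition~\ref{prop: red-shift} therefore holds with
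\begin{align*}
\tilde U&=\{\abs{\tilde r}<1,\ \abs{\tilde z}<1\},&K&=\{\abs{\tilde r}\leq\tfrac18,\ \abs{\tilde z}\leq L\},\\
\tilde U_1&=\{\abs{\tilde r}<\tfrac14,\ \abs{\tilde z}<L+1\},&\tilde Y&=\{\abs{\tilde r}<2,\ \abs{\tilde z}<L+2\} .
\end{align*}

The covector $\md t$ is not timelike.
However, $\md(t-c_3\tilde r)$ is timelike on $\R\times\tilde Y$, for a small fixed $c_3>0$ and small $p$.
Passing to this time function conjugates $P^p_\s$ by $e^{ic_3\s\tilde r}$.
By \eqref{eq: Leibniz}, this changes the norms by at most $C^N$ when $N\geq\abs{\Im\s}$, where $C$ is independent of $\e$.
Hence Corollary~\ref{cor: modes} holds for $P^p_\s$, and we use it with $\e=1/8$.

\textbf{Step 2: Absorption.}
For $\abs{z_0}<\delta_2$, let
\[
d(z_0)=\frac{\delta_2-\abs{z_0}}{2L+4} .
\]
Choose $\delta_2<1$ so small that the corollary applies to all $p=(d(z_0),z_0)$, and that the corresponding images of $\tilde Y$ lie in $U'$.
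Let $\mathcal M(z_0)$ be the norm $\norm v_{N,\la,\tilde U}$, computed with the rescaled derivatives for this $p$, but with the original measure $\md r\,\md z$.
Since $v$ is smooth and $d\leq1$, the supremum $\mathcal M$ of $\mathcal M(z_0)$ is finite.

If $\abs{z_1-z_0}\leq(L+1)d(z_0)$, then $\abs{z_1}<\delta_2$ and $\frac12\leq d(z_1)/d(z_0)\leq\frac32$.
The image of $\tilde U_1$ for $z_0$ is therefore covered by a bounded number of images of $\tilde U$ for such points $z_1$.
Moreover, the rescaled derivatives of order $k$ for $z_0$ are at most $4^k$ times those for $z_1$.
Corollary~\ref{cor: modes} now gives
\[
\mathcal M\leq C2^{-N}\mathcal M+C^N\Big(\norm{P_\s v}_{N-1,\la,U'}+\la^N\norm v_{L^2(U')}\Big).
\]
For large $N$, the first term can be absorbed.
Let $U$ be the image of $\tilde U$ for $z_0=0$.
Then $\norm v_{N,\la,U}\leq d(0)^{-2N}\mathcal M$, which proves \eqref{eq: main}.
The two consequences follow as in the proof of Theorem~\ref{thm: general}.
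\end{proof}

\section{Quasinormal modes of rotating black holes}\label{sec: Kerr}

It remains to study the orthogonal null geodesics in $M_*$.
For $\Omega=a/(r_0^2+a^2)$, the flow was analyzed in \cite{V13, PV25, PV24}.
We give a direct argument which covers every $\Omega$.

Let $q$ be the right-hand side of \eqref{eq: dual metric}.
The functions $\xi_t$, $\xi_\phi$ and $\cC$ are constant along its Hamiltonian flow.
Where $\mu\neq0$, we have
\begin{equation}\label{eq: BL}
q=\mu\hat\xi_r^2-\frac{\cW^2}\mu+\cC,\qquad\hat\xi_r=\xi_r-\frac{f\cW}\mu,
\end{equation}
and $\hat\xi_r$ is the momentum dual to $r$ in Boyer-Lindquist coordinates.
With $V(r)=\cW^2-\mu\cC$, it follows that, on $\{q=0\}$,
\begin{equation}\label{eq: radial}
\dot r^2=4V(r),\qquad\text{and}\qquad\ddot r=2V'(r)\ \text{ if }\dot r=0\text{ and }\mu>0 .
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm: Kerr} and~\ref{thm: Kerr counting}]
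Let $T$ be timelike on $\{r=r_0\}$.
If $\Lambda=0$, this holds for every $r_0>2m$, and we fix one such $r_0$.
No orthogonal null geodesic meets a point at which $T$ is timelike.

\textbf{Step 1: The regions beyond the horizons.}
Where $\mu<0$, the covector $\md r$ is timelike, so $G(\md t_*,\md r)\neq0$.
By \eqref{eq: dual metric}, this quantity has the sign of $-f$.
Hence the covector in the time cone of $\md t_*$ is $-\md r$ for $r<r_e$, and $\md r$ for $r>r_c$.
If $\Lambda>0$, the first hypothesis of Theorem~\ref{thm: counting} thus holds with a suitable function $\varrho=\varrho(r)$.
For all $\Lambda\geq0$, every orthogonal null geodesic exists as $t\to-\infty$, and it eventually lies over the compact set
\[
K=\{r_e-\delta/2\leq r\leq r_+\},
\]
where $r_+=r_c+\delta/2$ if $\Lambda>0$, and $r_+=r_0$ if $\Lambda=0$.
By Theorems~\ref{thm: general} and~\ref{thm: counting}, it suffices to show that its momentum is unbounded as $t\to-\infty$.

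\textbf{Step 2: The generators of the horizons.}
If $\xi$ is a multiple of $\md r$, then $\mu(r)=0$.
Hamilton's equations then give
\[
\frac{\md\xi_r}{\md t_*}=-\frac{\abs{\mu'(r)}}{2b(r^2+a^2)}\,\xi_r .
\]
By subextremality, $\abs{\xi_r}$ grows exponentially as $t\to-\infty$.

\textbf{Step 3: The remaining geodesics.}
Suppose that $\xi$ is not a multiple of $\md r$.
Consider the covector at $r=r_0$ which has $\hat\xi_r=0$ and the same time and angular components as $\xi$.
It is non-zero and annihilates the timelike vector $T$, so it is spacelike.
By \eqref{eq: BL}, this means that $V(r_0)<0$.
In particular, $\cC>0$.
We also have $V(r_e)=\cW(r_e)^2\geq0$ and
\[
V'''(r)=24\Big(b^2\xi_t^2+\frac{\Lambda\cC}3\Big)r\geq0,
\]
so $V'$ is convex for $r>0$.

Assume that the momentum is bounded as $t\to-\infty$.
The limit points of the geodesic in $T^*Y$ then form a non-empty compact invariant set, on which $q=0$ and on which $\xi_t$, $\xi_\phi$ and $\cC$ keep their values.
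Let $r_1$ and $r_2$ be the minimum and the maximum of $r$ on this set.
By \eqref{eq: radial}, we have $V(r_1)=V(r_2)=0$.
Now $V>0$ where $\mu<0$.
At a horizon, $V=0$ would imply $\cW=0$, and then $q=\cC>0$ by \eqref{eq: dual metric}.
Hence $r_1,r_2\in(r_e,r_c)\setminus\{r_0\}$, and \eqref{eq: radial} gives
\[
V'(r_1)\geq0,\qquad V'(r_2)\leq0 .
\]
If $r_1<r_0$, then $V'\leq0$ somewhere in $(r_e,r_1)$, and $V'<0$ somewhere in $(r_1,r_0)$.
Convexity gives $V'(r_1)<0$, a contradiction.
Otherwise $r_2>r_0$.
Then $V'<0$ somewhere in $(r_e,r_0)$, and $V'>0$ somewhere in $(r_0,r_2)$.
Convexity gives $V'(r_2)>0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: converse}(ii)]
We have just seen that admissibility is sufficient.
For the converse, take $\xi_\phi=1$ and $\xi_t=-\Omega$, so that $\cW=b(a-\Omega(r^2+a^2))$.
Inverting \eqref{eq: dual metric} gives
\begin{equation}\label{eq: length T}
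b^2(r^2+a^2\cos^2\theta)\,g(T,T)=b^{-2}c(\theta)\sin^2\theta\,\cW^2-\mu\,(1-a\Omega\sin^2\theta)^2 .
\end{equation}
Suppose that $\cW(r_0)=0$ for some $r_0\in[r_e,r_c]$, i.e.\ that $\Omega=a/(r_0^2+a^2)$.
Then $1-a\Omega\sin^2\theta>0$ and $\cW^2=O((r-r_0)^2)$.
Since the roots of $\mu$ are simple, \eqref{eq: length T} is negative for all $r\in(r_e,r_c)$ close to $r_0$, and $T$ is admissible.

Now let $T$ be inadmissible.
Then $\cW$ has no zero in $[r_e,r_c]$, so $\cW^2/\mu$ attains its minimum over $(r_e,r_c)$ at some $r_*$.
There is a $\theta$ such that $g(T,T)\geq0$ at $(r_*,\theta)$, and \eqref{eq: length T} shows that $\sin\theta\neq0$.
At this point, \eqref{eq: length T} says that $\cW^2/\mu\geq\cC|_{\xi_\theta=0}$.
Choose $\xi_\theta$ so that $\cC=\cW^2/\mu$, and let $\hat\xi_r=0$.
By \eqref{eq: BL}, this covector is null, and its geodesic has $r=r_*$ and $\hat\xi_r=0$ for all times.
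Its momentum is bounded, because $\xi_\phi$ and $\cC$ are conserved.
By part (i), which is proven in the appendix, \eqref{eq: main} fails for every $U$ which contains the sphere $\{r=r_*\}$.
\end{proof}

\begin{remark}\label{rmk: extremal}
In the extremal Kerr spacetime, where $\abs a=m$, even Theorem~\ref{thm: Kerr}(i) fails.
Take $f=-1$, and let $S(\theta)$ be an axisymmetric eigenfunction of $\Delta_{S^2}+m^2\sin^2\theta$, with eigenvalue $-\nu$.
Then $u=e^{t_*}\Psi(r)S(\theta)$ solves $\Box u=0$ if
\[
\big((r-m)^2\Psi'\big)'+2(r^2+m^2)\Psi'+(2r-\nu)\Psi=0 .
\]
The point $r=m$ is an irregular singular point.
By \cite[Ch.~7]{O74}, there is a solution on $r<m$ which behaves, together with its derivatives, like $e^{4m^2/(r-m)}$ times powers of $m-r$.
Extending it by zero to $r\geq m$ produces a smooth mode which is not analytic.
\end{remark}

\appendix

\section{Necessity of the red-shift}

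\begin{proof}[Proof of Theorem~\ref{thm: converse}(i)]
Square \eqref{eq: main}, integrate over $\s\in\R$, and use Plancherel's theorem.
For $u\in C_c^\infty(M)$, this gives
\begin{equation}\label{eq: spacetime}
\norm u_{L^2(\R;H^N(U))}\leq C\Big(\norm{\Box u}_{H^{N-1}(\R\times U')}+\norm u_{L^2(\R\times U')}+\norm{\pa_t^Nu}_{L^2(\R\times U')}\Big).
\end{equation}
Let $s\mapsto(x(s),\xi(s))$ be an orthogonal null geodesic, parametrized by the flow of $H_G$, with $y(0)\in U$.
Every compact segment of it is embedded in $M$, because $t$ is strictly monotone.

Near such a segment there are Gaussian beams $u_h$, see \cite{R82, Sb15}.
These are smooth functions for which $(h\pa)^\alpha h^2\Box u_h=o(h)$ and $(h\pa)^\alpha u_h=(i\xi)^\alpha u_h+o(1)$ in $L^2$ as $h\to0$, for all $\alpha$, and for which $\abs{u_h}^2\md\mathrm{vol}_g$ converges weakly to a measure on the segment.
Here $\xi$ is extended smoothly off the segment.
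The current $h\Im(\bar u_h\nabla u_h)$ is divergence free up to $o(1)$, so the limiting measure is a constant multiple of $\md s$.
We normalize it to be $\md s$.

Insert $h^N\chi(t)u_h$ into \eqref{eq: spacetime}, where $\chi$ is supported in the interior of the time interval of the segment.
The last two terms tend to zero, the final one because $\xi(T)=0$.
In $\Box(\chi u_h)$, only the commutator contributes to the limit.
We obtain
\[
\int_{y(s)\in U}\chi^2\abs\eta^{2N}\,\md s\leq C\int_{y(s)\in\overline{U'}}\Big(\frac{\md\chi}{\md s}\Big)^2\abs\eta^{2N-2}\,\md s,
\]
where $C$ is independent of the segment and of $\chi$.

Assume that $\abs\eta$ is bounded over $\overline{U'}$.
Take $\chi=1$ on a fixed neighborhood of $s=0$, so that the left-hand side has a positive lower bound.
Consider either direction of the geodesic.
If the geodesic leaves $\overline{U'}$, we let $\chi$ drop to zero outside $\overline{U'}$, which contributes nothing to the right-hand side.
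Otherwise it stays in a compact subset of $T^*Y$, and hence exists for all $s$ in that direction.
We then let $\chi$ drop to zero over a parameter interval of length $L$, which contributes $O(1/L)$.
Letting $L\to\infty$ gives a contradiction.
\end{proof}

\end{document}
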